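\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{thm}{Theorem}
\newcommand{\vol}{\mathop{\mathrm{vol}}\nolimits}
\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\bk}{\mathbf k}
\newcommand{\bn}{\mathbf n}
\newcommand{\Ss}{\Sigma^*}

\begin{document}
\title{Limit laws for the three-dimensional Lorentz process with cylindrical scatterers.\\
On the dynamical conjectures of N\'andori, Sz\'asz and Varj\'u.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A point particle moves in $\R^3$ and is reflected by a periodic family of disjoint round cylinders, not all parallel. We prove that its rescaled path always converges to a non-degenerate Brownian motion. If the axes span the space, the scaling is $\sqrt t$. If they are parallel to a plane, the scaling is $\sqrt{t\log t}$ along this plane, with the covariance predicted by Dettmann's horizon formula, and $\sqrt t$ across it. The radii are fixed and arbitrary, and no complexity hypothesis is made. For these tables this establishes the limit laws conjectured by N\'andori, Sz\'asz and Varj\'u, including their forecast for the billiard of Kr\'amli, Sim\'anyi and Sz\'asz. The exponential decay of correlations conjectured along with the limit laws can fail, and so can Dettmann's third conjecture.
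\end{abstract}

\section{Introduction}

This paper proves limit theorems for a class of multidimensional semi-dispersing Lorentz processes. We first describe the problem, then the earlier work and our method.

\subsection{The dynamical problem}

N\'andori, Sz\'asz and Varj\'u \cite{NSzV14} determined the tail of the free path length in a periodic Lorentz process, proving two conjectures of Dettmann \cite{D12}. Their purpose was to forecast the long time behavior of the particle in dimension three and higher. For ergodic cylindrical billiards they conjectured a dichotomy. The motion should be super-diffusive, with an explicit covariance, when some layer between two hyperplanes is free of scatterers, and diffusive otherwise. Their first example was the table with two orthogonal cylinders in $\mathbb T^3$, whose ergodicity goes back to \cite{KSSz89}.

We prove this dichotomy for all tables of disjoint round cylinders in $\R^3$ that are not all parallel. Such tables share a basic difficulty with systems of three or more hard balls. A collision leaves a direction of a wave front unexpanded, and hyperbolicity appears only when different kinds of collisions follow one another. In the example above the particle avoids one of the two cylinders for time $t$ with probability at least of order $1/t$, while it keeps hitting the other. Thus even the collision map mixes slowly.

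\subsection{Earlier work and the method}

In the plane, the limit law is due to Bunimovich and Sinai \cite{BS81} for finite horizon. For infinite horizon it was conjectured by Bleher \cite{B92} and proved in \cite{SzV07,ChD09}. In higher dimensions, \cite{Ch94,BT08} treat dispersing tables with finite horizon under complexity hypotheses. The closest result to ours is the recent theorem of Canestrari, Chen and Liverani \cite{CCL26}, who removed that hypothesis for spherical scatterers in $\mathbb T^3$ with finite horizon. Marklof and T\'oth \cite{MT16} proved super-diffusion in every dimension after taking the Boltzmann--Grad limit. For the tables considered here, Sim\'anyi \cite{Si04} proved ergodicity, and we know of no published limit law. See \cite{Sz17} for a survey.

We do not follow unstable manifolds as the singularities cut them. We count itineraries, each weighted by its inverse Jacobian. The count is compared with the Liouville measure through tubes of paths that may enter the scatterers slightly, a relative of the fattening in \cite{NSzV14}. The main estimate is the Excursion lemma. It bounds the total weight of everything that can happen between two uniformly hyperbolic moments.

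Several tools are classical: the convexity of the length functional (cf.~\cite{BFK98}), the square root law for collisions near a long flight \cite{B92,SzV07}, coupling, and Bernstein's blocks. Bounding the weight of bad itineraries is in the spirit of the pressure gap of \cite{CT16}. Passing to a larger torus to prove non-degeneracy is an idea of \cite{Ch94}, also used in \cite{CCL26}.

Section \ref{sec:results} states the results. Section \ref{sec:tubes} introduces the tubes, and Section \ref{sec:runs} applies them to collisions with parallel cylinders. The Excursion lemma is proved in Section \ref{sec:exc}, and Section \ref{sec:mix} deduces fast mixing for an induced map. The theorems are proved in Sections \ref{sec:proof} and \ref{sec:slow}. Examples and remarks close the paper.

\section{Setup and main results}\label{sec:results}

\subsection{Rods and the dynamics}

\paragraph{Scatterers}
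Let $\cL\subset\R^3$ be a lattice. A \emph{rod} is an open round cylinder whose axis is parallel to a vector of $\cL$. We fix an $\cL$-invariant family of rods, finite modulo $\cL$, with pairwise disjoint closures, and not all parallel. The radii may differ. Let $g>0$ be the least distance between two rods. The letter $e$ stands for a unit vector along an axis, and $r$ for the radius of the rod in question.

\paragraph{Dynamics}
Let $\tilde Q$ be the complement of the rods and $Q=\tilde Q/\cL$. The billiard flow $\Phi_t$ preserves the Liouville probability $\mu$ on $Q\times S^2$. The position in $\tilde Q$ is $q(t)$. By \cite{Si04} the flow is ergodic, and it remains so if $\cL$ is replaced by a sublattice of finite index.

The \emph{flux} of a set of collisions or flights is their expected number per unit time. We use the same word for the Liouville measure induced on any cross-section of the free motion in $\R^3/\cL$.

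\paragraph{Runs and switches}
At a collision with normal $\bn$ on a rod of direction $e$, put
\[
s=|v\times e|,\qquad p=|v\cdot\bn|,\qquad \gamma=p/s,\qquad \bk=e\times v/s .
\]
A \emph{run} is a maximal sequence of consecutive collisions with parallel rods. A \emph{switch} is a flight between two runs. During a run and the two adjacent switches, $v\cdot e$ is constant. We call $|v\cdot e|/s$ the \emph{slope} of the run and $q\cdot e$ the \emph{height}.

\paragraph{Planar tables}
The rods parallel to $e$ project to the discs of a periodic dispersing table $\tilde Q_e\subset e^\perp$. A run projects to a trajectory of this table, with speed $s$ and collision cosines $\gamma$. We use the following standard facts \cite{Y98,Ch99,ChM06}. The planar billiard is ergodic on every finite cover. Its collision map has a mixing Young tower with exponential tails, and consequently:
\begin{itemize}
\item[(Y)] The elements of the tower partition visited by an orbit form a stationary sequence with exponentially decaying strong mixing coefficients. Each term determines the two discs of the corresponding flight modulo the lattice, and $2l+1$ consecutive terms determine the middle collision up to $Ce^{-cl}$.
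\end{itemize}

\paragraph{Conventions}
We write $X\lesssim Y$ for $X\le CY$. Constants may depend on the table and on parameters already fixed. A quantity is \emph{negligible} in $m$ if it is $O(m^{-A})$ for every $A$.

\subsection{Horizons and slabs}

If the axes span $\R^3$, put $V=\{0\}$. In this case no plane avoids the rods.

Otherwise let $V$ be the plane they span and $\mathcal A$ the area of $V/(V\cap\cL)$. Non-parallel rods then lie in separate layers. The empty layers between the rods are the \emph{principal horizons}. Let $h_1,\dots,h_l$ be their widths, listed modulo $\cL$, and put
\begin{equation}\label{eq:sigma}
\sigma^2=\frac{\mathcal A}{4\vol Q}\sum_{i=1}^l h_i^2>0 .
\end{equation}
Theorem 1 of \cite{NSzV14} states that the probability of no collision up to time $t$ is asymptotic to the probability of remaining in a principal horizon. For a horizon of width $h$ and large $t$ the latter equals
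\[
\frac{\mathcal A}{2\vol Q}\int(h-t|y|)_+\,dy=\frac{\mathcal Ah^2}{2t\vol Q}.
\]
This event is invariant under rotations of the velocity in $V$. Hence, for a unit vector $\xi\in V$,
\begin{equation}\label{eq:tail}
F_\xi(t):=\int_{\{\text{no collision in }[0,t]\}}(\xi\cdot v)^2\,d\mu\sim\frac{\sigma^2}{t}.
\end{equation}

\begin{Def}
A {\rm trapping slab} is a set $\{y_1<q\cdot e<y_2\}$, where $e$ is the direction of a rod, that meets only rods parallel to $e$.
\end{Def}

\subsection{The conjectures}

Conjectures A and B of \cite{NSzV14} concern ergodic cylindrical billiards that satisfy a complexity hypothesis. Both predict exponential decay of correlations. Conjecture A predicts a central limit theorem when there is no principal horizon. Conjecture B predicts a limit law with scaling $\sqrt{t\log t}$ when there is one.

Dettmann's third conjecture, as stated in \cite{NSzV14}, concerns the correlations of centered H\"older functions at time $t$. It says that the orbits with a collision in $[0,t]$ contribute $o(F(t))$, where $F(t)$ is the measure of the other orbits.

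\subsection{Main results}

Let $\pi_V$ and $\pi_\perp$ be the orthogonal projections on $V$ and $V^\perp$.

\begin{thm}\label{t1}
Let the initial phase point have any absolutely continuous distribution. As $T\to\infty$, the process
\[
\frac{\pi_Vq(Tt)}{\sqrt{T\log T}}+\frac{\pi_\perp q(Tt)}{\sqrt T},\qquad 0\le t\le1,
\]
converges in law in $C([0,1],\R^3)$ to a Brownian motion with covariance $\sigma^2\pi_V+\mathcal D$. Here $\sigma^2$ is given by \eqref{eq:sigma} when $V$ is a plane, and the matrix $\mathcal D$ vanishes on $V$ and is positive definite on $V^\perp$.
\end{thm}

\begin{thm}\label{t2}
Suppose that the table has a trapping slab. For every $b>1$ there are H\"older functions whose correlations under the flow are not $O(t^{-b})$. The same is true for the collision map. If moreover $V=\{0\}$, then Dettmann's third conjecture fails.
\end{thm}

\noindent{\bf Remark.} The matrix $\mathcal D$ is given by the Green--Kubo series \eqref{eq:GK} of an induced map. The version of Theorem \ref{t1} in collision time follows by the ergodic theorem.

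\section{Long flights and the method of tubes}\label{sec:tubes}

\subsection{Long flights}

For a switch between directions $e$ and $e'$, primes refer to its final collision. Let $\nu=e\times e'/|e\times e'|$ and $\theta=|\bk\times\bk'|$, with $\bk,\bk'$ computed from the velocity of the switch.

\begin{Lem}\label{geo}
\begin{enumerate}
\item[(a)] A segment of length $\rho$ in $\tilde Q_e$ has displacement $\rho u+O(1)$, where the unit vector $u$ belongs to a finite set of lattice directions.
\item[(b)] Suppose a path in $\tilde Q_e$ starts or ends with a collision, and its direction stays within $\beta$ of a fixed lattice direction $u$ for a length $C$. Then $\gamma\lesssim\sqrt\beta$. In particular, along a planar trajectory the $l$-th collision after a free segment of length $\rho$ has $\gamma\le C_l\,\rho^{-2^{-l}}$.
\item[(c)] A flight of length $\tau$ adjacent to a collision satisfies $g\le s\tau\lesssim\gamma^{-2}$. Thus $\tau\lesssim p^{-2}$.
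\item[(d)] A switch of length $\tau$ satisfies $|v\cdot\nu|\ge g/\tau$ and
\[
\theta=\frac{|v\cdot(e\times e')|}{ss'}\gtrsim\frac1{\tau ss'}.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
(a) The $r$-neighborhood of the segment is convex and misses a translate of the planar lattice. By Khinchin's flatness theorem some nonzero vector of the dual lattice varies on it by $O(1)$. This vector has length $O(1/r)$, and we take $u$ orthogonal to it.

(b) Center the disc at $0$. The path passes the next translate of this disc in the direction $u$, and meanwhile its coordinate across $u$ changes by $O(\beta)$. So at the collision this coordinate has modulus $r-O(\beta)$, whence $|\bn\cdot u|\lesssim\sqrt\beta$. The second claim follows from (a) by induction, since a collision turns the planar velocity by $O(\gamma)$.

(c) The other end of the flight is at distance at least $g$ from the rod. The upper bound is (b).

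(d) The projections of the two rods on the line $\R\nu$ are at distance at least $g$. The formula for $\theta$ is the identity $|(e\times v)\times(e'\times v)|=|v\cdot(e\times e')|$.
\end{proof}

\subsection{Jacobians, gates and chains}

Identify the planes $v^\perp$ along a trajectory by the reflections. A Jacobi field $\zeta$ is affine during flights. At a collision $\dot\zeta$ jumps by $K(\bk\cdot\zeta)\bk$, where $K=2s/(r\gamma)$. By Lemma \ref{geo}(c), $K\tau\gtrsim1$ for both adjacent flights.

For the fields that vanish at the start of a trajectory segment, write $\dot\zeta=B\zeta$, and let $J$ be the determinant of $\dot\zeta(0)\mapsto\zeta(t)$. The matrix $B$ is symmetric and positive. It becomes $(B^{-1}+\tau)^{-1}$ after a flight and $B+K\bk\otimes\bk$ after a collision. Both maps are monotone, and $(\log J)^{\textstyle\cdot}=\operatorname{tr}B$. If a segment is cut in two, then
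\begin{equation}\label{eq:split}
J=J^-J^+\det(B^-+B^+),
\end{equation}
where $B^\pm$ come from the two ends. If the cut is at a collision, $K\bk\otimes\bk$ is added inside the determinant. Planar tables obey the scalar versions of these rules.

\begin{Def}
Fix a large number $G$. A switch is a {\rm gate} if $p>1/G$ at its initial collision and $\gamma>1/G$ at its final one. Its {\rm mark} is the point where it crosses the plane parallel to both rods and halfway between them. An {\rm excursion} is a trajectory segment between consecutive marks.
\end{Def}

By Lemma \ref{geo}, the quantities $\tau,1/s,1/s',1/\theta$ and $1/|v\cdot\nu|$ of a gate are bounded in terms of $G$. So there are finitely many pairs of rods modulo $\cL$ that carry gates, and the marks of each pair lie in a bounded set.

Let $\Pb$ be the normalized flux of the phase points at marks, and $\Psi$ the first return map to them. It is ergodic.

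The rest of this section treats two settings together. In the \emph{spatial} setting a \emph{block} is an excursion. In the \emph{planar} setting a block is a flight in $\tilde Q_e$, and no constant depends on $G$.

\begin{itemize}
\item The \emph{size} $\Lambda$ of a block is the largest of $2$, its duration, and the numbers $1/\gamma$ of its collisions.
\item A \emph{chain} is a sequence of consecutive blocks. Its \emph{itinerary} is the list of its scatterers modulo the lattice. In the spatial setting this includes the outer rods of the two end gates.
\item A \emph{virtual chain} obeys the reflection law at the listed scatterers, from outside, and ignores all the others.
\end{itemize}

A virtual chain minimizes length among the polygons that have the same endpoints and have their vertices in the listed closed scatterers. Indeed, the problem is convex, and the reflection law is its optimality condition. Two minimizers have parallel sides, by the equality case of the triangle inequality. Hence \emph{the itinerary and the endpoints determine a virtual chain}. With the endpoints as coordinates, the flux has density proportional to $1/J$ times the cosines at the two ends.

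Give a spatial chain the weight $w=1/J$. Give a planar chain the weight $w=(\gamma_{\rm first}\gamma_{\rm last})^{\alpha'}/J$, for any fixed $\alpha'\in(0,1/2]$. For a function $\phi\ge0$ of chains with $n$ blocks, put
\[
\Ss_n\phi=\sum_{\text{itineraries}}\ \sup\{\phi(x):x\text{ has this itinerary}\},\qquad Z(n)=\Ss_nw .
\]
The suprema are over true chains, and $Z(0)=1$. In the spatial setting the formula for the density gives
\begin{equation}\label{eq:dom}
\E\phi\lesssim\Ss_n(w\phi).
\end{equation}
At a mark, $B^-+B^+\gtrsim\bk\otimes\bk+\bk'\otimes\bk'\gtrsim I$. By \eqref{eq:split}, in both settings the weight of a concatenation is at most a constant times the product of the weights. So the sums $\Ss$ are submultiplicative, with a constant factor per cut.

We shall need the condition
\begin{equation}\label{eq:S}
\Ss_1(w\Lambda^\kappa)<\infty\quad\text{for some }\kappa>0 .
\end{equation}
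In the planar setting it holds for $\kappa<\alpha'$. Indeed, by Lemma \ref{geo} there are $O(\rho)$ itineraries of flights with length in $[\rho,2\rho]$, and for them $J\asymp\rho\le\Lambda\lesssim(\gamma_{\rm first}\gamma_{\rm last})^{-1}$. In the spatial setting \eqref{eq:S} is proved in Section \ref{sec:exc}.

\subsection{Tubes}

\begin{Lem}[Deformation]\label{def}
There are $\lambda>1$ and $c_1\in(0,1/10)$ such that the following holds for small $\delta$. Move one or both endpoints of a chain by at most $\delta$ along their planes or circles. Put $\delta_i=\delta\lambda^{-l}$, where $l$ is the number of blocks between block $i$ and the nearest moved endpoint. Suppose that the sizes satisfy
\begin{equation}\label{eq:size}
\Lambda_i\le\delta_i^{-c_1}\quad\text{for all }i.
\end{equation}
Then a virtual chain with the same itinerary joins the new endpoints. In block $i$ the collision points, velocities and cosines change by at most $\delta_i^{1/2}$. Moreover $\log J$ changes by $O(\delta^{1/2})$, and in the spatial setting so do the matrices $B$ at the ends.
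\end{Lem}

\begin{proof}
Move the endpoints at constant speed during a unit of time. Since $J>0$, the implicit function theorem continues the virtual chain as long as all $\gamma,s,\tau$ stay within a factor $2$ of their initial values.

The derivative of the chain is a sum of two Jacobi fields, each vanishing at one end. The norm of such a field increases away from that end. It is multiplied by some $\lambda>1$ in each block, because $B\gtrsim I$ just after a gate or a planar collision, and free motion of length at least $g/2$ follows. So the derivative has norm $O(\delta_i)$ in block $i$. There the collision points, the velocities and the quantities $\gamma,s,\tau,K,\bk$ have derivatives $O(\Lambda_i^C\delta_i)$. For small $c_1$ this closes the continuation and proves the first claim.

Next, $J=\det H\cdot\prod\tau^2$, or $\det H\cdot\prod\tau$ in the plane. Here $H$ is the quadratic form
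\[
H(\zeta)=\sum_{\text{flights}}\frac{|\zeta_{\rm end}-\zeta_{\rm start}|^2}{\tau}+\sum_{\text{collisions}}K(\bk\cdot\zeta)^2
\]
in the values of $\zeta$ at the collisions, with zero end values. The form $H$ controls $|\zeta|^2$ at each gate, respectively at each planar collision. Hence $|\zeta|^2\lesssim\Lambda_iH(\zeta)$ in block $i$, and the corresponding entries of $H^{-1}$ are $O(\Lambda_i)$. In the frames $(\bk,v\times\bk)$ the derivative $H'$ is block tridiagonal, with entries $O(\Lambda_i^C\delta_i)$. A block has $O(\Lambda_i)$ collisions, so
\[
|\operatorname{tr}(H^{-1}H')|\lesssim\sum_i\Lambda_i^{C}\delta_i\lesssim\delta^{1/2}.
\]
Finally, $\zeta_0\cdot B\zeta_0$ is the minimum of the same form with end values $0$ and $\zeta_0$. The minimizer is bounded by $|\zeta_0|$, so the derivative of $B$ obeys the same bound.
\end{proof}

The \emph{tube} of a chain is the set of virtual chains obtained by moving both endpoints. Its flux is $\gtrsim\delta^4w$.

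\begin{Lem}[Packing]\label{pack}
Consider a family of chains with $n$ blocks and distinct itineraries.
\begin{enumerate}
\item[(a)] Suppose that all sizes are at most $\delta^{-c_1}$, and that every virtual chain in the tubes crosses a cross-section $S$. Then $\sum w\lesssim n^2\delta^{-5}\,{\rm flux}(S)$.
\item[(b)] In the planar setting, \eqref{eq:size} alone implies $\sum w\lesssim\delta^{-4}$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Prolong spatial chains to their outer rods. Suppose two of the virtual chains share a phase point and then separate, in either direction of time. One of them is reflected, with $p\gtrsim\delta^{2c_1}$, at a point where the other enters the scatterer. The second goes on straight for a distance at least $g$, so it reaches a depth $\gtrsim\delta^{4c_1}$. This is impossible, since it stays within $O(\delta^{1/2})$ of a true trajectory.

So all the virtual chains through a phase point are subarcs of one path, and there are $O(n^2\delta^{-2c_1})$ of them. Comparing fluxes on $S$ proves (a).

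(b) Apply the same argument from the initial phase point, with $\delta_i$ in place of $\delta$ at flight $i$. It shows that the tubes have disjoint sets of initial points.
\end{proof}

\begin{Lem}\label{count}
If \eqref{eq:S} holds, then $Z(n)\le e^{o(n)}$. In the planar setting $Z(n)$ is bounded.
\end{Lem}

\begin{proof}
By submultiplicativity $P=\lim n^{-1}\log Z(n)$ exists. Take $\delta=e^{-\varepsilon n}$. Apply Lemma \ref{pack}(a) to the chains with all sizes at most $\delta^{-c_1}$, and cut the others at a larger block. This gives
\[
Z(n)\lesssim n^2e^{5\varepsilon n}+e^{-\kappa c_1\varepsilon n}\sum_{i<n}Z(i)Z(n-1-i).
\]
Thus $P\le\max(5\varepsilon,P-\kappa c_1\varepsilon)$ for every $\varepsilon>0$, and $P\le0$.

In the planar setting Lemma \ref{pack}(b) gives
\[
Z(n)\lesssim\delta^{-4}+\sum_{i<n}\delta_i^{\kappa c_1}Z(i)Z(n-1-i).
\]
We now know that $\sum_i\lambda^{-\kappa c_1i}Z(i)<\infty$. For a small fixed $\delta$ we get $Z(n)\le C+\frac12\max_{l<n}Z(l)$.
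\end{proof}

\section{Long runs}\label{sec:runs}

Fix a direction $e$, and a number $P>0$ with $Pe\in\cL$. Call a rod \emph{horizontal} if its direction $e'$ is orthogonal to $e$. There is a constant $C_0$ with the following property.
\begin{itemize}
\item[(B)] Suppose the heights along a path in $\tilde Q$ stay in an interval of length at most $r$ inside the range of heights of a horizontal rod. Then the path has extent at most $C_0$ in the direction $e\times e'$.
\end{itemize}
Indeed, the path cannot cross a translate of the rod whose range contains the interval, and such translates occur with bounded gaps. If $\cL\cdot e$ is discrete, use the translations in $\cL\cap e^\perp$. If it is dense, correct any translation by one of finitely many lattice vectors whose heights are $r/4$-dense modulo $P$.

Put $\alpha=10^{-6}$. For a planar trajectory with $m$ collisions let $k=\lceil m^{\alpha/2}\rceil$. Its \emph{core} is obtained by deleting the first $k$ and the last $k$ collisions.

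\begin{Def}
The trajectory is {\rm typical} if its core has the following properties.
\begin{enumerate}
\item[(T1)] Take any rod not parallel to $e$ and either orientation of the strip to which it projects. Some flight travels a length $m^{1/5}$ in this orientation inside the middle half of a lattice translate of the strip.
\item[(T2)] Any $k$ consecutive collisions have extent greater than $C_0$ in each direction $e\times e'$.
\item[(T3)] For $m^{1/20}\le\rho\le m^{1-2\alpha}$, at most $m^{1-\alpha}/\rho$ flights have length at least $\rho$.
\end{enumerate}
\end{Def}

The probability of being atypical is negligible in $m$, even if the three conditions are strengthened by constant factors. To see this, use (Y). Indicators that depend on windows at mutual distance at least $\sqrt k$ are independent, up to a negligible error in total variation. Windows of length $\sqrt k$ determine a collision up to a negligible error.

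In (T1) we thus have $\gtrsim m/k$ trials. Each has probability $\gtrsim m^{-2/5}$, the flux of the lines that cross the middle of the strip at an angle below $cm^{-1/5}$. In (T2) each stretch contains $\gtrsim\sqrt k$ trials. Each has probability $\gtrsim1$, by ergodicity on finite covers. In (T3) a flight has length at least $\rho$ with probability $O(\rho^{-2})$, by Lemma \ref{geo}(a). We apply Chernoff's bound in each residue class modulo $k$.

Let $\gamma_1,\dots,\gamma_m$ be the cosines of the trajectory. Put
\[
W=\gamma_1\gamma_m/J,\qquad H=\max(m,1/\gamma_1,\dots,1/\gamma_m),
\]
with $W=\gamma_1$ if $m=1$.

\begin{Lem}\label{planar}
Let $I\subset\{1,\dots,m\}$ have bounded cardinality. Then
\[
\Ss\Bigl(WH^{\alpha/8}\prod_{l\in I}\gamma_l^{\alpha-1}\Bigr)\lesssim m^\alpha,
\]
where the sum is over planar trajectories with $m$ collisions. The same sum over the atypical ones is negligible in $m$.
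\end{Lem}

\begin{proof}
Cut the trajectory at the collisions in $I$. By \eqref{eq:split} a cut at $l$ gains a factor $\gamma_l$. So Lemma \ref{count}, with $\alpha'=\alpha/4$, gives $\Ss(W\prod_I\gamma_l^{\alpha/2-1})\lesssim1$.

This yields the first claim even with $H^{\alpha/4}$. If $H\le m^4$, then $H^{\alpha/4}\le m^\alpha$. Otherwise $H=1/\gamma_l$ for some $l$. If $l\in I$, we have the exponent to spare. If $l\notin I$, use $H^{\alpha/4}\le\gamma_l^{-1/2}/m$, add $l$ to $I$, and sum over $l$.

It follows that the trajectories with $H>m^A$ contribute $O(m^{\alpha-A\alpha/8})$. For the others all weights and sizes are polynomial in $m$, and we apply Lemma \ref{pack}(a) with $\delta=m^{-C}$. The core of a virtual chain in the tube of an atypical trajectory is within $O(\lambda^{-k/2})$ of the true core. Either it enters a disc, to at most this depth, or it is a true trajectory violating the strengthened conditions. Both alternatives define cross-sections of negligible flux.
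\end{proof}

A run is \emph{flat} if its projection is typical and has $m\ge m_0$ collisions, where $m_0$ is a large constant.

\begin{Lem}\label{flat}
If a flat run in direction $e$ exists, then all rods not parallel to $e$ are horizontal. The slope of a flat run is at most $m^{-1+2\alpha}$. If none of its first $2k$ flights has planar length greater than $\sqrt m$, then the collision preceding the run has $p\lesssim m^{-1/5}$.
\end{Lem}

\begin{proof}
Let $z$ be the slope. Along the flights in (T1), the height above the axis of the rod changes by less than $P$, since otherwise a translate of the rod would be hit. Both orientations occur. Hence the rod is horizontal and $z\le m^{-1/10}$.

Suppose that $z>m^{-1+2\alpha}$. Fix an interval as in (B), of length $r$, together with its translates by $P\mathbb Z$. Measured in planar length, the height lies in these intervals during windows of length $r/z$, which repeat with period $P/z$. By (B) and (T2), a window inside the core contains fewer than $k$ collisions. So it meets a flight of length at least $\rho=r/(kz)$.

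A period contains $O(1/z)$ collisions, so $\gtrsim mz$ periods contain a collision of the core. To each of them, except the last two, assign such a flight meeting the next window. A flight is assigned at most three times. We obtain $\gtrsim m^{1-\alpha/2}/\rho$ flights of length at least $\rho$, contradicting (T3).

For the last claim we may assume, by Lemma \ref{geo}(c), that the switch before the run is shorter than $\sqrt m$. From its start to the $2k$-th collision the height then varies by $O(m^{-1/2+3\alpha})$. By (B) and (T2), the starting height is within this distance of the top or the bottom of the rod that the switch leaves. There $|\bn\cdot\nu|\lesssim m^{-1/4+2\alpha}$, and $p\le|\bn\cdot\nu|+|v\cdot e|$.
\end{proof}

\section{The excursion lemma}\label{sec:exc}

For a collision $c$, let $m_c$ be the number of collisions in its run. For an excursion or a run put
\[
\Gamma=\sum_{\mathcal C}\ \prod_{c\in\mathcal C}\gamma_c^{-9/10}m_c^{-3},
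\]
where $\mathcal C$ ranges over the sets of at most seven of its collisions, the empty set included. This factor will serve to show that long flights do not cluster.

\begin{Lem}[Excursion lemma]\label{exc}
Let $N$ be the number of runs in an excursion. If $\kappa$ is small and $G$ is large, then
\[
\Ss_1\bigl(J^{-1}\,2^N\Lambda^\kappa\,\Gamma\bigr)<\infty .
\]
\end{Lem}

\begin{proof}
In this proof only the constants written $C_G$ depend on $G$.

\paragraph{Notation}
Run $i$ has direction $e_i$, planar speed $s_i$ and $m_i$ collisions. Its projection has itinerary $\omega_i$ and the quantities $W_i,H_i$ of Section \ref{sec:runs}. Let $X_i$ be its first collision point and $\psi_i$ the angle between $v$ and $e_i$. The switch after it has parameters $\tau_i,\theta_i$. The opening gate has index $0$, and $X_{N+1}$ is the end of the closing gate. Let $T_i$ be the time from $X_i$ to $X_{i+1}$.

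The \emph{type} of the excursion records, for all $i$:
\begin{itemize}
\item the direction $e_i$, and whether run $i$ is flat;
\item the numbers $s_i,\tau_i,\theta_i,T_i$, rounded to powers of $2$;
\item the vector $u$ of Lemma \ref{geo}(a) for the projection of switch $i$ along $e_i$;
\item the sides on which the line of this switch passes the two axes, and the sign of $\bk\cdot\bk'$.
\end{itemize}
With the rounded values and a small constant $c_0$, define
\[
b_1=c_0\,\theta_0^2/\tau_0,\qquad b_{i+1}=c_0\bigl(\theta_i^2/\tau_i+\min(b_i,1/T_i)\bigr).
\]
The number $b_i\le1$ plays two roles. It bounds from below the curvature of the wave front in the direction not expanded by run $i$. It also bounds from above the uncertainty in $\psi_i$.

\paragraph{The Jacobian}
We claim that $B\ge2b_iI$ just after the collision at $X_i$. This is clear for $i=1$. If it holds for $i$, then also $B\ge\frac12K\bk\otimes\bk+b_iI$. The evolution of this diagonal matrix stays diagonal until $X_{i+1}$.

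In the direction $\bk$ the evolution is planar. By \eqref{eq:split} it expands by $\gtrsim s_i\tau_i/W_i$, and it ends with curvature $\gtrsim1/\tau_i$. In the other direction it expands by $1+b_iT_i$ and ends with curvature $(1/b_i+T_i)^{-1}$. The next collision adds $K'\bk'\otimes\bk'$ with $K'\gtrsim1/\tau_i$. Since $\bk\otimes\bk+\bk'\otimes\bk'\gtrsim\theta_i^2I$, the claim follows for $i+1$. Multiplying the expansions,
\begin{equation}\label{eq:J}
J^{-1}\le C_GC^N\prod_{i=1}^N\frac{W_i}{s_i\tau_i(1+b_iT_i)} .
\end{equation}

\paragraph{Counting positions}
Fix the type and all the $\omega_i$. Normalize the opening gate by a lattice translation. Cut the rod of $X_i$ into slices of length $1/s_i$ (rounded), and cut $[0,\pi]$ into intervals of length $b_i$. The $i$-th \emph{cell} is the pair formed by the slice containing $X_i$ and the interval containing $\psi_i$. The cells determine the itinerary, and the first has at most $C_G$ values.

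We claim that, given cell $i$, the number of possible cells $i+1$ is
\begin{equation}\label{eq:cells}
\lesssim s_{i+1}\tau_i(1+b_iT_i)f_i,
\end{equation}
where $f_i=\min(1,m_i^{-1+2\alpha}\tau_{i-1})$ if run $i$ is flat, and $f_i=1$ otherwise.

Drop the index $i$ and use primes for $i+1$. Bars refer to one fixed trajectory among those being counted. The planar length $\ell$ of the run equals $\bar\ell+O(1)$, because both projections minimize length. Let $\rho=s\tau$ be the planar length of the switch. The projection of $X'$ is the center of the last disc plus $\rho u+O(1)$. Since $|\cot\psi-\cot\bar\psi|\lesssim b/s^2$, the height of $X'$ is
\[
X\cdot e+(\ell+\rho)\cot\psi=\bar X\cdot e+(\bar\ell+\rho)\cot\bar\psi+O\bigl((1+bT)/s\bigr).
\]
So $X'$ lies within $O(1)$ of a fixed parallelogram. One side has length $O(\tau)$ and direction $\bar v+O(1/\tau)$, where $\bar v$ is the velocity of the switch. The other has length $O((1+bT)/s)$ and direction $e$.

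We have $e'=\pm\bar v+O(s')$ and $1/s'\lesssim\tau$. Hence the whole slice containing $X'$ lies within $O(1)$ of a bounded dilate of the parallelogram. This neighborhood has volume $O(\tau(1+bT))$. The slices are disjoint and have volume $\asymp1/s'$, so there are $O(s'\tau(1+bT))$ of them.

If the run is flat, we may replace $b$ in this count by $z=m^{-1+2\alpha}$. As $zT\gtrsim1$, this multiplies the bound by $O(z/b)$. Suppose $z\tau_{i-1}\le1$. The preceding rod is horizontal, and on the preceding switch $|v\cdot e|\le z\lesssim|v\cdot\nu|$. Thus $s_{i-1}\asymp|v\cdot\nu|$, $\theta_{i-1}\gtrsim1$ and $b\gtrsim1/\tau_{i-1}$. This gives the factor $f_i$.

\paragraph{Counting angles}
To finish \eqref{eq:cells}, take two of the trajectories with $X'$ in the same slice, and denote differences by $\Delta$. We must show $|\Delta\psi'|\lesssim b'$.

We have $\Delta X'=tv+O(1)$ with $|t|\lesssim\tau$. The planar length and the change of height from $X$ to $X'$ form the vector $T(\sin\psi,\cos\psi)$. Its difference is
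\[
t(\sin\psi,\cos\psi)+\bigl(O(1),O(1/s)\bigr),
\]
whose component normal to $(\sin\psi,\cos\psi)$ is $O(1)$. Therefore
\begin{equation}\label{eq:psi}
|\Delta\psi|\lesssim\min(b,1/T).
\end{equation}

Next let $\chi$ be the angle of the projected switch in $e^\perp$. We show $|\Delta\chi|\lesssim\theta/\rho$. By Lemma \ref{geo}(c,d), both $1/\rho$ and the squared cosines at the two ends of the switch are $O(\theta)$. In particular we may assume that $\rho$ is large.

Put the origin on the axis of the rod that the switch leaves. Let $X^*$ be the point of the other axis nearest to the line of the switch. Let $d,d'$ be the signed distances of this line from the two axes. Then
\[
X^*\cdot\bk=d-d'\,\bk\cdot\bk' .
\]
Here $|d|=r\sqrt{1-\gamma^2}=r+O(\theta)$, likewise for $d'$, and $|\bk\cdot\bk'|=1-O(\theta^2)$. All signs are fixed by the type, so $\Delta(X^*\cdot\bk)=O(\theta)$. Moreover $\Delta X^*=O(1/s')e'$ and $|e'\cdot\bk|=\theta s'$. Hence $X^*\cdot\Delta\bk=O(\theta)$. The left side has modulus $\gtrsim\rho|\Delta\chi|$, which proves the bound on $\Delta\chi$.

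It follows that $|\Delta v|\lesssim|\Delta\psi|+\theta/\tau$. Use the frame $v,\bk,\mathbf h$ in which $e=v\cos\psi+s\mathbf h$. We have $v\cdot\Delta v=O(|\Delta v|^2)$, and so $|\mathbf h\cdot\Delta v|\lesssim|\Delta\psi|+|\Delta v|^2/s$. Also $e'=v\cos\psi'\pm\theta s'\bk+O(s')\mathbf h$. Thus
\[
|\Delta\psi'|\lesssim\frac{|e'\cdot\Delta v|}{s'}\lesssim|\Delta\psi|+\theta|\Delta v|+\Bigl(\frac1s+\frac1{s'}\Bigr)|\Delta v|^2\lesssim|\Delta\psi|+\frac{\theta^2}\tau .
\]
The last step uses $1/s+1/s'\lesssim\tau$ and \eqref{eq:psi}. This proves \eqref{eq:cells}.

\paragraph{Reduction to one run}
In the product of \eqref{eq:J} and \eqref{eq:cells} the ratios $s_{i+1}/s_i$ telescope, and $C_GC^N\prod W_if_i$ remains.

Let $p_i$ and $g_i$ be the values of $p$ and $\gamma$ at the start of switch $i$, and put $M_i=H_i/p_{i-1}$. Lemma \ref{geo} gives
\[
1/s_i,\ \tau_{i-1},\ 1/\theta_{i-1}\lesssim M_i^2,\qquad T_i\lesssim M_i^3 .
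\]
Summing over the dyadic values of a quantity $X\gtrsim1$ costs at most a factor $CX^\kappa$. So $\Lambda^\kappa$ and the sum over types together cost at most $C_GC^N\prod M_i^{12\kappa}$. For $i\ge2$ we have $M_i\ge G$, since switch $i-1$ is not a gate.

If $s_i$ is small, then $s_{i-1}\gtrsim1$ and $1/s_i\lesssim\tau_{i-1}\lesssim g_{i-1}^{-2}$. Thus always $p_i\gtrsim g_ig_{i-1}^2$, and
\[
1\le C_GC^N\prod_{i=1}^Np_{i-1}^{1/60}g_i^{-1/20}.
\]
Altogether, the excursions with $N$ runs contribute at most $C_G(CG^{-\kappa}\mathcal S)^N$, where
\[
\mathcal S=\sum_{e,\,m,\,\omega}\ \sup\ Wf\,\Gamma\,(H/p)^{13\kappa}p^{1/60}\gamma_m^{-1/20}.
\]
The supremum is over the runs with planar itinerary $\omega$, and $p$ refers to the preceding collision. Since $\mathcal S$ does not depend on $G$, it suffices to show that it is finite. Take $13\kappa\le\alpha/8$.

\paragraph{Finiteness of $\mathcal S$}
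By Lemma \ref{planar}, the nonempty sets in $\Gamma$ contribute $O(\sum_mm^{\alpha-2})$. By the same lemma, the runs that are not flat have a finite contribution. There remain the flat runs, with $\Gamma$ replaced by $1$.

Let $\tau$ be the length of the preceding switch. Since $s\asymp1$, Lemma \ref{geo}(b) gives
\[
\tau\lesssim\tau^{\alpha+2^{-10}}\prod_{l\le10}\gamma_l^{\alpha-1}.
\]
As $\tau\lesssim p^{-2}$, the expression in $\mathcal S$ is
\[
\lesssim m^{-1+2\alpha}\,p^{1/100}\;WH^{\alpha/8}\gamma_m^{-1/20}\prod_{l\le10}\gamma_l^{\alpha-1}.
\]
Lemma \ref{flat} leaves two cases. In the first, $p^{1/100}\lesssim m^{-1/500}$. In the second, one of the first $2k$ flights is longer than $\sqrt m$. The eleventh collision after it has $\gamma\lesssim m^{-2^{-12}}$, so
\[
1\lesssim m^{-2^{-13}}\sum_{10<l\le3k}\gamma_l^{-1/2}.
\]
In both cases Lemma \ref{planar} bounds the sum over $\omega$ by $Cm^{-1+4\alpha-2^{-13}}$. This is summable in $m$.
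\end{proof}

From now on $G$ and $\kappa$ are fixed, and Lemma \ref{count} applies in the spatial setting.

\section{Mixing of the excursions}\label{sec:mix}

Let $a_i$, $i\in\mathbb Z$, be the itinerary of the $i$-th excursion. Under $\Pb$ this is a stationary sequence. Let $\cP_n$ be the $\sigma$-field generated by the $a_i$ with $i<n$, and $\cF_n$ the one generated by those with $i\ge n$.

\subsection{Regular times}

Consider an excursion together with both its gates. Its \emph{margin} is the least of the following numbers: the distances of its flights from the rods they do not join, and the values of $|p-1/G|$ and $|\gamma-1/G|$ at its collisions. Put $\Lambda^*=\max(\Lambda,1/\text{margin})$.

Let $S_\varepsilon$ be the cross-section made of two parts. The first consists of the collisions where $p$ or $\gamma$ is within $\varepsilon$ of $1/G$. The second consists of the closest approaches of a line to an axis, at a distance within $\varepsilon$ of the radius. The flux of $S_\varepsilon$ is $O(\varepsilon)$. Together with Lemma \ref{exc} this gives $\Pb(\Lambda^*>u)\lesssim u^{-\kappa}$.

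Fix a small $\eta>0$. Call $j$ \emph{$k$-regular} if
\[
\Lambda_i^*\le e^{\eta\max(k,|i-j|)}\quad\text{for all }i\in\mathbb Z.
\]
Let $R_k$ be the event that $0$ is $k$-regular. Then $1-\Pb(R_k)\lesssim e^{-ck}$.

\begin{Lem}\label{reg}
If $k_0$ is large, then with probability $1-O(e^{-cn})$ at least half of the integers in $[0,n)$ are $k_0$-regular.
\end{Lem}

\begin{proof}
First consider the chains of $2l+1$ blocks whose middle block has $\Lambda^*>e^{\eta l}$. We claim that $\Ss w\lesssim e^{-cl}$ over these chains. Put $\delta=e^{-\eta l/10}$. Those having a block of size greater than $\delta^{-c_1}$ contribute at most $e^{o(l)}\delta^{\kappa c_1}$, by Lemma \ref{count}. In the others the middle block has margin less than $e^{-\eta l}$. In their tubes this block moves by $O(\lambda^{-l/2})=O(e^{-\eta l})$. So Lemma \ref{pack}(a) applies with $S=S_{Ce^{-\eta l}}$, and it proves the claim.

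Let $l_i$ be the largest integer with $\Lambda_i^*>e^{\eta l_i}$. The irregular integers form the union of the intervals $[i-l_i,i+l_i]$ with $l_i\ge k_0$. Outside an event of probability $O(e^{-cn})$, those that meet $[0,n)$ lie in $[-2n,3n]$. If they cover $n/2$ points, then a disjoint subfamily covers at least $n/6$ points.

Fix such a family, and cut the chain at the ends of its intervals. By \eqref{eq:dom}, the claim and Lemma \ref{count}, its probability is at most
\[
C_\varepsilon^{\,1+n/k_0}e^{\varepsilon n}e^{-cn/6}
\]
for every $\varepsilon>0$. The number of families is $O(e^{\varepsilon n})$ if $k_0$ is large. Choose $\varepsilon$ small and then $k_0$ large.
\end{proof}

\subsection{Exchanging futures}

\begin{Lem}[Exchange]\label{exch}
Let $k$ be large, and let $\cW$ be the event that $a_{-k},\dots,a_{k-1}$ take given values. Let $A,A'\in\cP_k$ and $E,E'\in\cF_{-k}$ be subsets of $\cW$. Then
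\[
\Pb(A\cap E\cap R_k)\,\Pb(A'\cap E'\cap R_k)\le(1+e^{-ck})\,\Pb(A\cap E')\,\Pb(A'\cap E).
\]
\end{Lem}

\begin{proof}
By approximation we may assume that $A,A',E,E'$ depend only on the chain between the marks $-n$ and $n$. Take $x,y\in\cW\cap R_k$, lifted so that they meet the same rods between the marks $-k$ and $k$.

\paragraph{The two trajectories are close}
Let $z_i,v_i$ be the position and velocity at mark $i$, and let $\Delta$ denote the difference between $x$ and $y$ at corresponding points. The product $\Delta q\cdot\Delta v$ increases by $\frac12(\tau_x+\tau_y)|\Delta v|^2$ along a flight, and by $r(p_x+p_y)|\Delta\bn|^2$ at a collision.

At a gate, $p\gtrsim1$ at both ends, and $e,e',v$ are uniformly independent. So $\Delta v$ and the two $\Delta\bn$ control $\Delta z_i$. With $I_i=\Delta z_i\cdot\Delta v_i$ we obtain
\[
|\Delta z_i|^2+|\Delta v_i|^2\lesssim I_{i+1}-I_{i-1}.
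\]
Let $U_l$ be the sum of the left sides over $|i|\le l$. For $l\le k$,
\[
U_{l-1}\lesssim I_l-I_{-l}\lesssim U_l-U_{l-1}\lesssim1 .
\]
Hence $|\Delta z_i|+|\Delta v_i|\lesssim\delta^2$ for $|i|\le k/2$. Here $\delta=e^{-c_2k}$, and $c_2$ does not depend on $\eta$. We take $\eta$ so small that regularity implies \eqref{eq:size}, with $\Lambda^*$ in place of $\Lambda$, for the deformations below.

\paragraph{Gluing}
Let $z$ be a point of the plane of gate $0$ within $\delta/2$ of $z_0(x)$. By Lemma \ref{def}, deform the past of $x$ so that it ends at $z$, and the future of $y$ so that it starts at $z$. The far endpoints stay fixed. The displacements are smaller than the margins, so both pieces are true trajectories with the same gates as before.

As a function of $z$, the total length has Hessian $B^-+B^+\asymp I$, restricted to the plane. Its gradient at $z_0(x)$ is $O(\delta^2)$. So it has a critical point, where the two velocities agree. We obtain a true chain $[x,y]$ with the past symbols of $x$ and the future symbols of $y$.

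\paragraph{The Jacobian}
In the coordinates given by the symbols and the endpoints, the map
\[
(x,y)\mapsto([x,y],[y,x])
\]
is a permutation of coordinates. It remains to see that it changes the product of the two densities by a factor $1+O(e^{-ck})$. Use \eqref{eq:split} at mark $0$. By Lemma \ref{def}, the deformations change $\log J^\pm$, $B^\pm$ and the end cosines by $O(\delta^{1/2})$. So we only need $B^\pm(x)-B^\pm(y)=O(e^{-ck})$.

The minimizing field that defines $B^-$ has norm $O(\lambda^{-k/2})$ at the mark $-\lfloor k/2\rfloor$. Starting the chain at that mark therefore changes $B^-$ by $O(\lambda^{-k/2})$. By uniqueness, the shortened chain of $y$ is the deformation of that of $x$ given by Lemma \ref{def}. So their matrices differ by $O(\delta^{1/2})$. The same applies to $B^+$.
\end{proof}

We use two special cases, for $A,E\subset\cW$ as above:
\begin{align}
\Pb(A\cap R_k)\,\Pb(E\cap R_k)&\le(1+e^{-ck})\,\Pb(A\cap E)\,\Pb(\cW),\label{eq:low}\\
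\Pb(A\cap E\cap R_k)\,\Pb(\cW\cap R_k)&\le2\,\Pb(A)\,\Pb(E).\label{eq:up}
\end{align}
Fix a large $k_0$. A \emph{rectangle} is a set $\cW\cap R_{k_0}$ of positive measure, with $k=k_0$. There are finitely many rectangles, since regularity bounds the durations.

\subsection{The mixing rate}

\begin{Lem}\label{mix}
The tail field $\bigcap_n\cF_n$ has finitely many atoms, which $\Psi$ permutes cyclically. Each rectangle lies in one atom. If $\Pb_0$ is $\Pb$ conditioned on an atom, then
\[
|\Pb_0(A\cap E)-\Pb_0(A)\Pb_0(E)|\lesssim e^{-c\sqrt n}\qquad(A\in\cP_0,\ E\in\cF_n).
\]
\end{Lem}

\begin{proof}
Let $E$ be a tail event of positive measure and $\mathcal R$ a rectangle. The distance of $\Psi^nE$ from $\cP_0$ tends to $0$. By \eqref{eq:low},
\[
\Pb(\mathcal R\cap\Psi^nE)\,\Pb(\mathcal R\setminus\Psi^nE)\to0 .
\]
By ergodicity the first factor does not tend to $0$. Hence $\Pb(E)\ge\Pb(\mathcal R)$, and the tail field is finite. Its atoms are permuted cyclically by ergodicity. The same two limits now show that each atom belongs to $\cP_0$ and that $\mathcal R$ lies in one atom.

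Apply \eqref{eq:low} to $A$ and to $\cW\setminus A$. This gives
\[
\Bigl|\Pb(A\cap E)-\frac{\Pb(A)\Pb(E)}{\Pb(\cW)}\Bigr|\le e^{-ck}\Pb(\cW)+2\Pb(\cW\setminus R_k).
\]
Summing over $\cW$, for every $\cP_0$-measurable $f$ with $|f|\le1$ we get
\begin{equation}\label{eq:markov}
\bigl\|\E(f\mid\cF_0)-\E(f\mid a_0,\dots,a_{2k-1})\bigr\|_1\lesssim e^{-ck}.
\end{equation}

Suppose also that $f$ has mean zero and is supported on an atom. Let $n$ be large, and assume $\|f\|_1\ge e^{-c'n}$ with $c'$ small. By Lemma \ref{reg} there are $j\in[n,2n)$ and a rectangle $\mathcal R$ such that $\int_{\Psi^{-j}\mathcal R}f_+\gtrsim\|f\|_1$. Applying \eqref{eq:low} to the level sets of $f_+$, we find
\[
\E(f_+\mid\cF_{3n})\gtrsim\|f\|_1\,\Pb(\Psi^{-j}\mathcal R\mid\cF_{3n}).
\]
By reverse martingale convergence for the finitely many rectangles, the last factor is $\gtrsim1$ on three quarters of the atom. The same holds for $f_-$. Therefore
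\[
\|\E(f\mid\cF_{3n})\|_1\le(1-c)\|f\|_1 .
\]
By \eqref{eq:markov}, $\E(f\mid\cF_{3n})$ is within $O(e^{-cn})$ in $L^1$ of its conditional expectation on $\cP_{5n}$. The latter is again bounded by $1$, centered, and supported on the atom. Iterating $n$ times gives $\|\E(f\mid\cF_{5n^2})\|_1\lesssim e^{-cn}$, which proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{sec:proof}

Fix a rectangle $\mathcal R$ and the atom that contains it. In this section probabilities and expectations refer to $\Pb_0$. A \emph{cycle} is a trajectory segment between consecutive returns to the atom. It consists of a fixed number of excursions. Let $\bar T$ be its mean duration.

Choose representatives modulo $\cL$ for the pairs of rods that carry gates. The pair of each gate is the translate of its representative by a unique lattice vector. Let $Y_i\in\cL$ be the increment of this vector over cycle $i$. It is a function of the symbols of that cycle, and $Y_0+\dots+Y_{n-1}$ is the displacement over $n$ cycles up to $O(1)$. Since $\int v\,d\mu=0$, the ergodic theorem gives $\E Y_0=0$.

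Let $D$ be the diameter of cycle $0$ and $D_\perp$ that of its projection on $V^\perp$.

\subsection{Tail estimates}

\begin{Lem}\label{tails}
With $\varepsilon=10^{-5}$ the following hold.
\begin{enumerate}
\item[(a)] $\Pb_0(D>u)\lesssim u^{-2}$ and $\Pb_0(D_\perp>u)\lesssim u^{-2-\varepsilon}$.
\item[(b)] $\Pb_0(|Y_0|>u,\ |Y_j|>u)\lesssim u^{-2-\varepsilon}$, uniformly in $j\ge1$.
\item[(c)] $\E\min((\xi\cdot Y_0)^2,u^2)\sim2\sigma^2\bar T\log u$ for every unit vector $\xi\in V$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $\beta=10^{-4}$ and $L=u^{1-2\varepsilon}$. A flight is \emph{long} if its length $\tau$ exceeds $L$. A long flight is \emph{ordinary} if $V$ is a plane and:
\begin{itemize}
\item $|\pi_\perp v|\le C/\tau$;
\item $|v\cdot e|$ and $|v\times e|$ are at least $L^{-\beta}$ for all $e$;
\item the three collisions before it and the three after it lie in runs with at most $L^{2\beta}$ collisions.
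\end{itemize}

\paragraph{Other long flights}
The long flights with velocity in a given set have flux at most $1/L$ times the measure of the set. By Lemma \ref{geo}(a), for each $e$ the velocity is within $C/\tau$ of one of finitely many planes containing $e$. If two of these planes differ, the velocity lies in a set of measure $O(L^{-2})$. If they all agree, they equal $V$. So the long flights have flux $O(L^{-2})$, and those violating one of the first two conditions have flux $O(L^{-2-\beta})$.

Suppose the first two conditions hold. Apply Lemma \ref{geo}(b) three times, each time projecting along the rod that is hit and taking the projection of $V$ as the lattice direction. The $l$-th collision before or after the flight satisfies
\begin{equation}\label{eq:casc}
\gamma\lesssim L^{\beta-2^{-l}},\qquad l=1,2,3 .
\end{equation}
So the velocity changes by much less than $L^{-\beta}$, and the runs of these collisions have slopes at least $L^{-\beta}/2$. By Lemma \ref{flat}, such a run with more than $L^{2\beta}$ collisions is atypical. The collision flux projects to a multiple of the planar one, so this case has negligible flux. Altogether the long flights that are not ordinary have flux $O(u^{-2-\varepsilon})$.

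\paragraph{Two ordinary flights}
Given two ordinary flights, select the three collisions before the first, the collision that ends the first, and the three collisions after the second. By \eqref{eq:casc} these seven collisions lie in the excursions of the two flights, and
\[
\prod\gamma_c^{-9/10}m_c^{-3}\gtrsim L^{\frac9{10}\cdot\frac94-50\beta}=L^{2.02}.
\]
Apply \eqref{eq:dom} and Lemmas \ref{count} and \ref{exc}. The expected number of pairs of distinct ordinary flights, one in cycle $0$ and one in cycle $j\ge0$, is
\begin{equation}\label{eq:pairs}
\lesssim e^{o(j)}u^{-2.01}.
\end{equation}

\paragraph{The rest of the cycle}
The collisions in runs of slope at most $z$ have flux $O(z)$. By Lemma \ref{flat}, the runs with at least $m$ collisions therefore have flux $O(m^{-2+2\alpha})$. The number of runs in a cycle has an exponential tail, by Lemma \ref{exc}. So, outside an event of probability $O(u^{-5/2})$, the cycle has at most $u^{\varepsilon/4}$ runs, each has at most $u^{3/2}$ collisions, and those with more than $u^{\varepsilon/2}$ collisions are flat.

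We claim that, up to a negligible event, every stretch of these runs without long flights has displacement $O(u^{\varepsilon/2}L)$. This is clear for the short runs. In a flat run the height changes by at most $m^{2\alpha}L\le u^{\varepsilon/2}L$.

The planar displacement is, up to $O(1)$, a sum of vectors between centers of discs, which we may truncate at length $L+C$. For the stationary planar billiard the truncated vectors are centered, by time reversal, and have variance $O(\log u)$. By (Y) the absolute values of their covariances sum to $\mathsf v=O(\log^2u)$. For centered, exponentially strongly mixing variables bounded by $M$, Theorem 2 of \cite{MPR09} states that a sum of $n$ terms exceeds $x$ in modulus with probability at most
\[
C\exp\bigl(-cx^2/(n\mathsf v+M^2+xM\log^2n)\bigr).
\]
This proves the claim.

We have found an event of probability $O(u^{-2-\varepsilon})$ outside which the following holds. The cycle has at most one long flight, that flight is ordinary, and the remaining pieces have diameter at most $u^{1-\varepsilon}$. By \eqref{eq:pairs}, the expected number of long flights on the exceptional event is also $O(u^{-2-\varepsilon})$. Since the flights longer than $u/2$ have flux $O(u^{-2})$, this proves (a).

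\paragraph{Proof of (b)}
Let $K$ be a large constant. For $j\le K\log u$ use \eqref{eq:pairs}. For $j\ge\log^3u$ use Lemma \ref{mix} and (a). In the remaining range, Lemma \ref{reg} provides, with probability $1-O(u^{-3})$, a regular time between the two cycles at distance at least $k_0$ from both. By \eqref{eq:up}, each such time contributes $O(u^{-4})$.

\paragraph{Proof of (c)}
Let $N(u)$ be the flux of the flights with $\tau|\xi\cdot v|>u$. Up to $O(u^{-2-\varepsilon})$, the probability $\Pb_0(|\xi\cdot Y_0|>u)$ lies between the two numbers $\bar TN(u\pm3u^{1-\varepsilon})$. Since $N(u)\lesssim u^{-2}$, integration gives
\[
\E\min((\xi\cdot Y_0)^2,u^2)=\bar T\int\min(\tau^2(\xi\cdot v)^2,u^2)\,d\,{\rm flux}+O(1).
\]
For $\tau\le u$ the integrand equals $2(\xi\cdot v)^2\int_0^u(\tau-t)_+\,dt$. The flights with $\tau>u$ contribute $O(1)$ to the integral of either expression. So the right side is $2\bar T\int_0^uF_\xi(t)\,dt+O(1)$, and \eqref{eq:tail} completes the proof.
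\end{proof}

\subsection{Convergence}

Put $\varepsilon'=\varepsilon/20$. If $h,h'$ are real functions with $|h(y)|,|h'(y)|\le|y|$, then for $j\ge1$
\begin{equation}\label{eq:cov}
|\operatorname{Cov}(h(Y_0),h'(Y_j))|\lesssim e^{-c\sqrt j}.
\end{equation}
Indeed, split $|Y_0|$ and $|Y_j|$ dyadically. By Lemmas \ref{mix} and \ref{tails}, the levels $x\le y$ contribute
\[
\lesssim xy\min\bigl(e^{-c\sqrt j},\,y^{-2},\,x^{-2-\varepsilon}\bigr).
\]
The geometric mean of the three bounds, with weights $\varepsilon',\frac12+\varepsilon',\frac12-2\varepsilon'$, makes this summable over $x$ and $y$. In particular the series
\begin{equation}\label{eq:GK}
\mathcal D=\frac1{\bar T}\sum_{j\in\mathbb Z}\E\,(\pi_\perp Y_0\otimes\pi_\perp Y_j)
\end{equation}
converges.

Consider $O(n)$ cycles. Let $U=\sqrt n(\log n)^{1/4}$. Put $Y_i'=Y_i$ if $|Y_i|\le U$ and $|\pi_\perp Y_i|\le n^{1/2-\varepsilon'}$, and $Y_i'=0$ otherwise. By Lemma \ref{tails}(a),
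\[
\Pb_0(Y_0'\ne Y_0)=o(1/n),\qquad|\E Y_0'|\lesssim\Pb_0(Y_0'\ne Y_0)^{1/2}=o(n^{-1/2}).
\]
The same lemma shows that the diameters of the cycles vanish in the limit after normalization. So it suffices to treat the centered sums of the $Y'_i$.

Split the indices into groups of length $b=\lfloor n^{\varepsilon'/2}\rfloor$, separated by gaps of length $\lfloor\sqrt b\rfloor$. The sum over a group takes polynomially many values. By Lemma \ref{mix} these sums are therefore independent up to $o(1)$ in total variation. The same holds for the sums over the gaps.

By \eqref{eq:cov} and Lemma \ref{tails}(c), the covariance of a group sum is asymptotic to $b\bar T\sigma^2\log n$ times the identity on $V$, and to $b\bar T\mathcal D$ on $V^\perp$. Its mixed entries are $O(b)$, by Lemma \ref{tails}(a) and H\"older's inequality. The gaps do not contribute to the limit, by Kolmogorov's inequality.

By Lemma \ref{tails}(b), a given group contains two terms larger than $n^{1/2-\varepsilon'}$ with probability $O(b^2n^{-1-7\varepsilon'})$. Such groups are absent with probability tending to one, and they contribute $O(b^3n^{-7\varepsilon'})$ to the Lindeberg sum. In the other groups and gaps, all partial sums are $O(U)$ in $V$ and $o(\sqrt n)$ in $V^\perp$.

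The invariance principle for Lindeberg arrays now applies. The partial sums, divided by $\sqrt{n\log n}$ in $V$ and by $\sqrt n$ in $V^\perp$, converge to a Brownian motion with covariance $\bar T(\sigma^2\pi_V+\mathcal D)$. By the ergodic theorem $n$ cycles last a time $n\bar T(1+o(1))$, which gives the limit in Theorem \ref{t1} under $\Pb_0$.

For an ergodic map, convergence in law of asymptotically invariant random elements passes to all absolutely continuous initial laws \cite{Z07}. An absolutely continuous law for the flow reaches the atom after an almost surely finite time, with an absolutely continuous law. This gives the convergence as stated.

\subsection{Non-degeneracy}

Suppose $\xi\cdot\mathcal D\xi=0$ for some nonzero $\xi\in V^\perp$. By \eqref{eq:cov} the partial sums of $\xi\cdot Y_i$ are bounded in $L^2$. So $\xi\cdot Y_0$ is the coboundary of a centered function $h\in L^2$. By the mean ergodic theorem, $-h$ is the Ces\`aro limit of the forward sums and $h$ is that of the backward sums. Thus $h$ is measurable with respect to both $\cF_0$ and $\cP_0$.

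Apply \eqref{eq:low} to the sets $\{h<t\}$ and $\{h>t\}$. It follows that $h$ is constant on $\mathcal R$. Hence the lattice displacement between two visits to $\mathcal R$ lies almost surely in $\cL\cap\xi^\perp$. This group is contained in a proper sublattice $\cL'$ of finite index. In $\tilde Q/\cL'$, almost no orbit starting in one lift of $\mathcal R$ visits another lift. This contradicts ergodicity and completes the proof of Theorem \ref{t1}.\qed

\section{Proof of Theorem \ref{t2}}\label{sec:slow}

The translates of a trapping slab miss the rods of other directions, so $\cL\cdot e$ is discrete. Let $\phi\ge0$ be a nonzero smooth $(\cL\cdot e)$-periodic function supported in the heights of these translates. Let $\varphi\ge0$ be a smooth bump function with $\varphi(0)>0$. Put
\[
f_L(q,v)=\phi(q\cdot e)\,\varphi(Lv\cdot e).
\]
This function does not change at collisions. Its mean is $O(1/L)$, and its $\vartheta$-H\"older norm is $O(L^\vartheta)$. Inside the slab $v\cdot e$ is conserved. Hence the autocorrelation of $f_L$ at time $cL$ is $\gtrsim1/L$ if $c$ is small.

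The same holds for the collision map at time $\lfloor cL\rfloor$. Indeed, the collision measure on the rods parallel to $e$ is the product of the planar measure, Lebesgue measure in the height, and a smooth density in $v\cdot e$. With planar probability at least $1/2$, the first $cL$ flights have total length $O(cL)$.

Take $2\vartheta<b-1$, and suppose all $\vartheta$-H\"older pairs had correlations $O(t^{-b})$. The uniform boundedness principle would give $1/L\lesssim L^{2\vartheta-b}$, which is false.

If $V=\{0\}$, then $F(t)=O(t^{-2})$ by the first step in the proof of Lemma \ref{tails}. Dettmann's third conjecture would then make all H\"older correlations $O(t^{-2})$, which we have just excluded.\qed

\section{Examples}

\paragraph{Example 1: Two orthogonal cylinders in $\mathbb T^3$.}
Take two disjoint rods of radius $r<1/4$, parallel to the first and second coordinate axes \cite{KSSz89}. Let $z$ and $w$ be the two gaps between them in the third direction. By Theorem \ref{t1},
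\[
\Bigl(\frac{q_1(Tt)}{\sqrt{T\log T}},\ \frac{q_2(Tt)}{\sqrt{T\log T}},\ \frac{q_3(Tt)}{\sqrt T}\Bigr)
\]
converges to three independent non-degenerate Brownian motions. The first two have variance
\[
\frac{z^2+w^2}{4(1-2\pi r^2)},
\]
which is the value forecast in Example 1 of \cite{NSzV14}. There are trapping slabs orthogonal to both axes, so correlations do not decay exponentially.

\paragraph{Example 2: Three orthogonal cylinders in $\mathbb T^3$.}
Take rods of radius $r<1/4$ around the line $\{q_2=0,\ q_3=1/2\}$ and its images under cyclic permutations of the coordinates. There is no principal horizon, and the motion is diffusive. There are trapping slabs in three directions, so Dettmann's third conjecture fails.

\section{Concluding remarks}

\begin{enumerate}
\item For disjoint rods in $\R^3$, the limit laws of Conjectures A and B hold without any complexity hypothesis. Their other conclusion, exponential decay of correlations, fails whenever there is a trapping slab. We have not examined whether these tables satisfy the complexity hypothesis.

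\item Intersecting cylinders, and in particular hard balls, are not covered. The Packing lemma uses that two nearby true trajectories can separate only at a nearly tangential collision. This is false at a corner.

\item In dimension four the dichotomy itself probably needs correction. Take three thin cylinders in $\mathbb T^4$ with bases in the coordinate planes $(q_1,q_2)$, $(q_2,q_3)$ and $(q_3,q_4)$. There is no principal horizon. Yet with probability at least of order $1/t$, the coordinate $q_2$ keeps the particle away from the first two cylinders for time $t$, and meanwhile $q_1$ moves uniformly. We expect super-diffusion in this case, but we have not proved it.
\end{enumerate}

\begin{thebibliography}{NSzV14}

\bibitem[B92]{B92} P. M. Bleher. Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon. \textit{J. Stat. Phys.} \textbf{66} 315--373, (1992).

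\bibitem[BFK98]{BFK98} D. Burago, S. Ferleger and A. Kononenko. Uniform estimates on the number of collisions in semi-dispersing billiards. \textit{Annals of Mathematics} \textbf{147} 695--708, (1998).

\bibitem[BS81]{BS81} L. A. Bunimovich and Ya. G. Sinai. Statistical properties of Lorentz gas with periodic configuration of scatterers. \textit{Comm. Math. Phys.} \textbf{78} 479--497, (1981).

\bibitem[BT08]{BT08} P. B\'alint and I. P. T\'oth. Exponential decay of correlations in multi-dimensional dispersing billiards. \textit{Annales Henri Poincar\'e} \textbf{9} 1309--1369, (2008).

\bibitem[CCL26]{CCL26} G. Canestrari, S. Chen and C. Liverani. Sinai billiards and the Lorentz gas in dimension three. arXiv:2612.34990, (2026).

\bibitem[Ch94]{Ch94} N. Chernov. Statistical properties of the periodic Lorentz gas. Multidimensional case. \textit{J. Stat. Phys.} \textbf{74} 11--53, (1994).

\bibitem[Ch99]{Ch99} N. Chernov. Decay of correlations and dispersing billiards. \textit{J. Stat. Phys.} \textbf{94} 513--556, (1999).

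\bibitem[ChD09]{ChD09} N. Chernov and D. Dolgopyat. Anomalous current in periodic Lorentz gases with infinite horizon. \textit{Russian Math. Surveys} \textbf{64}, (2009).

\bibitem[ChM06]{ChM06} N. Chernov and R. Markarian. \textit{Chaotic Billiards.} American Mathematical Society, (2006).

\bibitem[CT16]{CT16} V. Climenhaga and D. J. Thompson. Unique equilibrium states for flows and homeomorphisms with non-uniform structure. \textit{Adv. Math.} \textbf{303} 745--799, (2016).

\bibitem[D12]{D12} C. P. Dettmann. New horizons in multidimensional diffusion: The Lorentz gas and the Riemann Hypothesis. \textit{J. Stat. Phys.} \textbf{146} 181--204, (2012).

\bibitem[KSSz89]{KSSz89} A. Kr\'amli, N. Sim\'anyi and D. Sz\'asz. Ergodic properties of semi-dispersing billiards. I. Two cylindric scatterers in the 3-D torus. \textit{Nonlinearity} \textbf{2} 311--326, (1989).

\bibitem[MPR09]{MPR09} F. Merlev\`ede, M. Peligrad and E. Rio. Bernstein inequality and moderate deviations under strong mixing conditions. \textit{High Dimensional Probability V}, IMS Collections \textbf{5} 273--292, (2009).

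\bibitem[MT16]{MT16} J. Marklof and B. T\'oth. Superdiffusion in the periodic Lorentz gas. \textit{Comm. Math. Phys.} \textbf{347} 933--981, (2016).

\bibitem[NSzV14]{NSzV14} P. N\'andori, D. Sz\'asz and T. Varj\'u. Tail asymptotics of free path lengths for the periodic Lorentz process. On Dettmann's geometric conjectures. \textit{Comm. Math. Phys.} \textbf{331} 111--137, (2014). arXiv:1210.2231.

\bibitem[Si04]{Si04} N. Sim\'anyi. Proving the ergodic hypothesis for billiards with disjoint cylindric scatterers. \textit{Nonlinearity} \textbf{17} 1--21, (2004).

\bibitem[Sz17]{Sz17} D. Sz\'asz. Multidimensional hyperbolic billiards. arXiv:1701.02955, (2017).

\bibitem[SzV07]{SzV07} D. Sz\'asz and T. Varj\'u. Limit laws and recurrence for the planar Lorentz process with infinite horizon. \textit{J. Stat. Phys.} \textbf{129} 59--80, (2007).

\bibitem[Y98]{Y98} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. \textit{Annals of Mathematics} \textbf{147} 585--650, (1998).

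\bibitem[Z07]{Z07} R. Zweim\"uller. Mixing limit theorems for ergodic transformations. \textit{J. Theoret. Probab.} \textbf{20} 1059--1071, (2007).

\end{thebibliography}
\end{document}
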